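\documentclass[12pt]{amsart}
\usepackage[shortlabels]{enumitem}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue, urlcolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[equation]{Example}
\newtheorem{definition}[equation]{Definition}
\setlist[enumerate]{label=\textup{(\alph*)}}

\newcommand{\bA}{\mathbf{A}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\Ql}{\overline{\mathbf{Q}}_{\ell}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\defn}[1]{\emph{#1}}
\newcommand{\arxiv}[1]{\href{http://arxiv.org/abs/#1}{{\tiny\tt arXiv:#1}}}
\DeclareMathOperator{\str}{str}
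\DeclareMathOperator{\astr}{astr}
\DeclareMathOperator{\brk}{brk}
\DeclareMathOperator{\bias}{bias}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Sing}{Sing}

\title[Strength and bias with polynomial dependence on the degree]{Strength and bias over finite fields, with polynomial dependence on the degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We bound the strength of a form of degree $d$ over any finite field by a polynomial in $d$ and the codimension $c$ of its singular locus. The bound is $O(d^7c)$ if the characteristic exceeds $d$, and $O(d^8c^2)$ in general. As an application, we prove the ``bias implies low rank'' theorem with bounds polynomial in the degree, over every field with at least $(d+1)^3$ elements. No such bounds exist over fields with $o(d/\log d)$ elements.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

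The \defn{strength} of a form is the number of reducible forms needed to write it as a sum. Over a finite field, a form that is unevenly distributed, or that has a large singular locus, must have small strength. When the degree is fixed and less than the characteristic, the bounds in these statements are now known up to a constant factor. However, the known constants grow at least exponentially with the degree. In this paper, we prove bounds that are polynomial in the degree.

\subsection{An application}

We begin with the consequence of our results for the distribution of polynomials.

Let $f \in K[x_1, \ldots, x_n]$ be a form of degree $d \ge 2$ over a field $K$. Its \defn{strength} (or \defn{Schmidt rank}) $\str(f)$ is the least $r$ such that
\begin{displaymath}
f = g_1h_1+\cdots+g_rh_r
\end{displaymath}
for some forms $g_i$ and $h_i$ over $K$ of positive degree. Now let $K=\bF_q$ have characteristic $p$, and fix a non-trivial additive character $\psi$. The \defn{bias} of a polynomial $P \in \bF_q[x_1,\ldots,x_n]$ is
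\begin{displaymath}
\bias(P) = \bigg| q^{-n} \sum_{x \in \bF_q^n} \psi(P(x)) \bigg|.
\end{displaymath}

Green and Tao \cite{GT} discovered that a polynomial of degree $d<p$ with $\bias(P) \ge q^{-s}$ is a function of boundedly many polynomials of lower degree, with a bound independent of $n$. Kaufman and Lovett \cite{KL} removed the condition on $p$, and Bhowmick and Lovett \cite{BhL} made the bound independent of the field. These bounds are of Ackermann type. For $p>d$, Janzer \cite{Janzer} and Mili\'cevi\'c \cite{M} obtained bounds polynomial in $s$, with an exponent depending on $d$. Cohen and Moshkovitz \cite{CM} obtained a linear bound over large fields, and Moshkovitz and Zhu \cite{MZ1} a nearly linear bound over all finite fields. Very recently, Chen and Ye \cite{CY2} proved the partition rank versus analytic rank conjecture, which gives the following result.

\begin{theorem} \label{thm:known}
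For each $d \ge 2$ there is a constant $C_d$ with the following property. Suppose $p>d$, let $P$ be a polynomial of degree $d$ over $\bF_q$ with leading form $f$, and let $s \ge 1$. If $\bias(P) \ge q^{-s}$ then $\str(f) \le C_d \cdot s$.
\end{theorem}

The dependence on $s$ is optimal, as the form $\sum_{i=1}^s x_iy_i^{d-1}$ shows. What remains is the dependence on $d$; this problem is raised, in the setting of multilinear forms, by Lampert and Moshkovitz \cite[\S 1.1]{LM}. The efficient bounds above are all proved by replacing $P$ with its associated $d$-linear form. This step applies the Cauchy--Schwarz inequality about $d$ times, and so multiplies $s$ by about $2^d$. Over small fields an exponential loss is unavoidable:

\begin{example} \label{ex:small}
Let $f=\sum_{i=1}^m x_{i,1} \cdots x_{i,d}$ and put $\beta=(1-1/q)^{d-1}$. Then $\bias(f)=(1-\beta)^m$. The singular locus of $f$ has codimension $2m$, and so $\str(f)=m$. Taking $m=\lfloor 1/(2\beta) \rfloor$ gives $\bias(f) \ge q^{-1}$ and $\str(f) \ge \lfloor \frac12 \exp((d-1)/q) \rfloor$.
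\end{example}

A bound polynomial in $d$ therefore requires $q$ to be at least a constant times $d/\log d$. We show that a polynomial lower bound on $q$ is also sufficient.

\begin{theorem} \label{thm:bias}
There is an absolute constant $C$ with the following property. Suppose $d \ge 2$ and $q \ge (d+1)^3$. Let $P$ be a polynomial of degree $d$ over $\bF_q$ with leading form $f$, let $s \ge 1$, and suppose $\bias(P) \ge q^{-s}$.
\begin{enumerate}
\item If $p>d$ then $\str(f) \le C d^7 s$.
\item In every characteristic, $\str(f) \le C d^7 s^2$.
\end{enumerate}
\end{theorem}

Note that $P$ is a function of $2\str(f)+1$ polynomials of degree $<d$. Since $\str(f) \le n$ always holds, a bound exponential in $d$ says nothing once $d$ is much larger than $\log n$. Theorem~\ref{thm:bias} remains non-trivial when $d$ is a small power of $n$.

\subsection{Main results}

Let $\Sing(f) \subset \bA^n$ be the common zero locus of $f$ and its partial derivatives. The \defn{Birch rank} $\brk(f)$ is the codimension of $\Sing(f)$ in $\bA^n$. Our main theorem applies to all finite fields.

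\begin{theorem} \label{thm:main}
There is an absolute constant $C$ such that the following holds for every form $f$ of degree $d \ge 2$ over $\bF_q$.
\begin{enumerate}
\item If $p>d$ then $\str(f) \le C d^7 \brk(f)$.
\item In every characteristic, $\str(f) \le C d^7 (1+\log_q d) \brk(f)^2$.
\end{enumerate}
\end{theorem}

Write $\astr(f)$ for the strength of $f$ over the algebraic closure. If $f=\sum_i g_ih_i$ then $\Sing(f)$ contains the common zeros of all the $g_i$ and $h_i$, and so $\brk(f) \le 2\astr(f)$.

\begin{corollary} \label{cor:astr}
Over any finite field, $\str(f)=O(d^8\astr(f)^2)$. If $p>d$ then $\str(f)=O(d^7\astr(f))$.
\end{corollary}

For fixed $d$, and characteristic $0$ or $>d$, linear bounds for strength in terms of Birch rank were proved for various infinite fields by Baily and Lampert \cite{BaL} and by Chen and Ye \cite{CY1}, and they follow for finite fields from \cite{CY2}. These results also go through multilinear forms. In small characteristic, Bik, Draisma, and Snowden \cite{BDS} showed that $\str(f)$ is bounded in terms of $\astr(f)$, $d$, and the field, without an explicit bound.

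The closest result with polynomial dependence on $d$ is due to Kazhdan, Lampert, and Polishchuk \cite{KLP}. They prove $\str(f) \le (d-1)\brk(f)$ over algebraically closed fields of characteristic not dividing $d$, by expanding $f$ at a smooth point of $\Sing(f)$. Over another field, their argument needs a subvariety of $\Sing(f)$ of small codimension with a smooth \emph{rational} point. Over a finite field, two things stand in the way. First, $\Sing(f)$ is defined by many equations and its components may be permuted by Frobenius, so it is not clear that it has any non-zero rational point. Second, the rational points are not Zariski dense in any variety of positive dimension, so we cannot simply choose a generic one.

The first problem is handled by a short argument with Chevalley's theorem, and most of the paper is devoted to the second. For $p>d$, we construct a smooth variety through many rational points of $\Sing(f)$ that is \emph{approximately} contained in $\Sing(f)$. This lets us subtract from $f$ a form of small strength so as to halve the Birch rank. In small characteristic we use perverse sheaves instead, to find a geometrically irreducible subvariety of $\Sing(f)$ of controlled codimension and degree.

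\subsection{Limitations}

Our decompositions do not respect multilinearity, so we do not obtain a bound for partition rank that is polynomial in $d$. We also do not obtain a linear bound when $p \le d$, and Theorem~\ref{thm:bias} does not cover fields whose size lies between $d/\log d$ and $(d+1)^3$. We have not tried to optimize the exponent~$7$.

\subsection{Outline}

In \S \ref{s:bg}, we collect some elementary lemmas. In \S \ref{s:points}, we show that cones of small codimension have many rational points. We prove Theorem~\ref{thm:main}(a) in \S \ref{s:large} and Theorem~\ref{thm:main}(b) in \S \ref{s:small}; these two sections are independent of each other. Finally, in \S \ref{s:bias}, we deduce Theorem~\ref{thm:bias}.

\subsection{Notation and terminology}

We use the following conventions.
\begin{itemize}
\item The codimension of a closed subset of an affine space is the least codimension of one of its components.
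\item The \defn{density} of a variety $X \subset \bA^N$ over $\bF_q$ is $|X(\bF_q)|/q^N$.
\item A \defn{cone} is a non-empty closed subset of $\bA^N$ defined by polynomials that are homogeneous for some assignment of positive integer weights to the variables. It is \defn{defined in degree $\le d$} if the weights, and the weighted degrees of these polynomials, are at most $d$.
\item We write $[t^m]\,h$ for the coefficient of $t^m$ in $h$.
\item All implied constants are absolute, and $\ell$ is a prime different from $p$.
\end{itemize}

\section{Background} \label{s:bg}

In this section, we record the basic facts about strength, cones, and counting solutions that we need.

\subsection{Field extensions}

The following lemma is from \cite[\S 7]{BDS}.

\begin{lemma} \label{lem:descent}
Let $f$ be a form over $K$ and let $L/K$ be an extension of degree $k$. Then the strength of $f$ over $K$ is at most $k$ times its strength over $L$.
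\end{lemma}

\begin{proof}
Suppose $f=\sum_i g_ih_i$ over $L$. Expand $g_i=\sum_j \xi_j g_{i,j}$ in a $K$-basis $\xi_1,\ldots,\xi_k$ of $L$. Applying a $K$-linear retraction $\pi \colon L \to K$ to coefficients gives $f=\sum_{i,j} g_{i,j}\,\pi(\xi_jh_i)$.
\end{proof}

\subsection{Charts and Taylor expansions} \label{ss:chart}

A \defn{chart} of codimension $r$ over $K$ is a locally closed subscheme $\Sigma \subset \bA^n$, together with linear coordinates $(z,u)=(z_1,\ldots,z_{n-r},u_1,\ldots,u_r)$ on $\bA^n$, such that $z \colon \Sigma \to \bA^{n-r}$ is \'etale. Any smooth $K$-point of a subvariety of $\bA^n$ has an open neighborhood in that subvariety which is a chart.

Let $w \in \Sigma(K)$. The formal neighborhood of $w$ in $\Sigma$ is parametrized by $w+(z,G(z))$ for a unique $G \in K[[z]]^r$ with $G(0)=0$. Let $g_{i,j}$ be the degree $j$ part of $u_i-G_i(z)$. For a form $f$ of degree $d$, let $f_{\Sigma,w}$ be the degree $d$ part of the power series $f(w+(z,G(z)))$. This form is zero if $f$ vanishes on $\Sigma$. The next lemma is the argument of \cite{KLP}, with a remainder term added.

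\begin{lemma} \label{lem:taylor}
Maintain the above notation.
\begin{enumerate}
\item The form $f-f_{\Sigma,w}$ lies in the ideal generated by the $g_{i,j}$ with $1 \le i \le r$ and $1 \le j \le d$.
\item If $\nabla f(w)=0$ then $\str(f-f_{\Sigma,w}) \le (d-1)r$.
\end{enumerate}
\end{lemma}

\begin{proof}
In $K[[z,u]]$ we can write
\begin{displaymath}
f(w+(z,u))-f(w+(z,G(z))) = \sum_{i=1}^r (u_i-G_i(z)) \cdot h_i.
\end{displaymath}
Let $h_{i,j}$ be the degree $j$ part of $h_i$. The degree $d$ part of $f(w+(z,u))$ is $f$ itself, and so
\begin{displaymath}
f-f_{\Sigma,w}=\sum_{i=1}^r\sum_{j=1}^d g_{i,j}h_{i,d-j}.
\end{displaymath}
This proves (a). Comparing coefficients of $u_i$ in the first identity shows that $h_{i,0}=(\partial f/\partial u_i)(w)$. Thus in (b) the terms with $j=d$ vanish.
\end{proof}

\subsection{Cones}

We will use the following observation repeatedly.

\begin{lemma} \label{lem:cone}
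For $i=1,\ldots,k$, let $X_i \subset \bA^{N_i}$ be a cone and let $h_i \colon \bA^N \to \bA^{N_i}$ be a polynomial map with $h_i(0)=0$. Then $\bigcap_i h_i^{-1}(X_i)$ has codimension at most $\sum_i \codim(X_i)$.
\end{lemma}

\begin{proof}
By taking products, we may assume $k=1$. Every component of $X_1$ contains the origin. Thus the graph of $h_1$ meets every component of $\bA^N \times X_1$, and the result follows from the affine dimension theorem.
\end{proof}

\subsection{Upper bounds for the number of solutions}

A subvariety of $\bA^N$ over $\overline{\bF}_q$ of pure dimension $e$ and degree $\Delta$ contains at most $\Delta q^e$ points of $\bF_q^N$. This standard fact follows by slicing with the level sets of a non-constant coordinate.

\begin{lemma} \label{lem:sz}
If $X \subset \bA^N$ is defined by polynomials of degree $\le d$ over $\bF_q$ and has codimension $c$, then its density is at most $(d/q)^c$.
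\end{lemma}

\begin{proof}
Over $\overline{\bF}_q$, the zero locus of $c$ general linear combinations of the equations contains $X$, has pure codimension $c$, and has degree at most $d^c$.
\end{proof}

\begin{lemma} \label{lem:bezout}
Give the variables $y_1,\ldots,y_N$ positive integer weights $\omega_1,\ldots,\omega_N$, and for $1 \le i \le N$ let $H_i$ be a polynomial of weighted degree at most $\delta_i$. Then $H_1,\ldots,H_N$ have at most $\prod_i \delta_i/\omega_i$ isolated common zeros.
\end{lemma}

\begin{proof}
Work over the algebraic closure, and substitute for $y_i$ a general polynomial of degree $\omega_i$ in a new variable $x_i$. Each isolated zero has $\prod_i \omega_i$ preimages, which are again isolated, and $H_i$ becomes a polynomial of degree at most $\delta_i$. Now apply B\'ezout's theorem.
\end{proof}

\section{Rational points on cones} \label{s:points}

A cone of small codimension contains, over a large extension field, a variety defined by few equations. To produce points over the ground field, we regard elements of the extension as polynomials in a generator, and look for solutions of small degree. The ingredients are familiar from the theorems of Tsen and Springer.

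\begin{proposition} \label{prop:points}
Let $d \ge 2$, and let $X$ be a cone over $\bF_q$ of codimension $c$ that is defined in degree $\le d$. Then $X$ has density at least $q^{-d^3c}$.
\end{proposition}

\begin{proof}
We may assume $c \ge 1$.

\textit{Case 1: all weights equal $1$.} Say $X \subset \bA^N$. Choose $k=de$ so that, over $L=\bF_{q^k}$, some component of $X$ of codimension $c$ has a smooth $L$-point. By Lemma~\ref{lem:taylor}(a), there are forms $g_{i,j}$ over $L$ of degree $j$, for $1 \le i \le c$ and $1 \le j \le d$, whose common zeros lie in $X$. Let $\theta$ generate $L$ over $\bF_q$, and put $s=cd^2(d+1)/2$. We have $s+1 \le d^3c$. If $N \le s$ then the origin alone gives the required density, so suppose $N>s$.

Let $V \subset \bF_q^N$ be a subspace of dimension $s+1$. We claim that $V$ contains a non-zero point of $X$. The polynomials $\gamma \in V[t]$ of degree $<e$ form a vector space of dimension $e(s+1)$. The condition $g_{i,j}(\gamma(\theta))=0$ amounts to the vanishing of $k$ forms of degree $j$ on this space, with coefficients in $\bF_q$. The sum of all these degrees is $kcd(d+1)/2=es$. By Chevalley's theorem, there is a non-zero $\gamma$ with $\gamma(\theta) \in X$. If $h$ is one of the defining forms of $X$, then $h(\gamma(t)) \in \bF_q[t]$ has degree $<k$ and vanishes at $\theta$, and so it is zero. The leading coefficient of $\gamma$ is therefore a non-zero point of $X \cap V$.

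Averaging over $V$, we see that $X$ contains at least a fraction $q^{-s-1}$ of the non-zero vectors of $\bF_q^N$. It also contains the origin, so its density is at least $q^{-s-1}$.

\textit{Case 2: the general case.} Adding variables that do not occur in the equations changes neither codimension nor density. We may thus assume that there are exactly $N$ variables of each weight $1,\ldots,d$, with $N$ as large as we like. Identify $\bF_q^N$ with the field $\bF_{q^N}$, whose multiplication is a bilinear map over $\bF_q$, and consider the polynomial map
\begin{displaymath}
\bA^{N(d+1)} \to \bA^{Nd}, \qquad (\tau,x_1,\ldots,x_d) \mapsto (x_1,\tau x_2,\ldots,\tau^{d-1}x_d).
\end{displaymath}
The inverse image of $X$ is defined by ordinary forms of degree $\le d$, and has codimension at most $c$ by Lemma~\ref{lem:cone}. By Case~1, its density is at least $q^{-d^3c}$. For each fixed rational $\tau \ne 0$, the map is a bijection on rational points. Thus $X$ has density at least $q^{-d^3c}-q^{-N}$. Now let $N \to \infty$.
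\end{proof}

\section{Large characteristic} \label{s:large}

Suppose that a tuple $\Phi$ of polynomials has many rational zeros. In this section, we find a smooth variety through one of these zeros on which $\Phi$ approximately vanishes to high order. The variety is obtained by repeatedly imposing the vanishing of derivatives of $\Phi$, as in the deflation method for singular solutions of polynomial systems \cite{LVZ}. At each stage we differentiate along only a bounded number of random arcs. This introduces a small error, but it keeps the equations simple enough to control over a field whose size depends only on $d$.

\subsection{Statement of results}

Throughout this section, $d \ge 2$ and
\begin{displaymath}
M=200d^4, \qquad \Lambda=M^d, \qquad Q_0=(\Lambda d)^{2d^2}.
\end{displaymath}
We work over a field $\bF$ with $Q \ge Q_0$ elements and characteristic $p>d$. Our goal is the following theorem.

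\begin{theorem} \label{thm:large}
Every form $f$ of degree $d$ over $\bF$ satisfies $\str(f) \le 12d^4\brk(f)$.
\end{theorem}

Fix a tuple $\Phi$ of polynomials of degree $\le d$ on $\bA^n$ over $\bF$. Let $\Sigma$ be a chart of codimension $r$. For $m \ge 0$, let $\cA_m=\cA_m(\Sigma)$ be the affine space of \defn{arcs}
\begin{displaymath}
\gamma=\gamma_1t+\cdots+\gamma_mt^m, \qquad \gamma_j \in \bA^{n-r}.
\end{displaymath}
We give the coordinates of $\gamma_j$ weight $j$. Since $z$ is \'etale on $\Sigma$, a point $w$ of $\Sigma$ and an arc $\gamma$ determine a unique formal arc $w * \gamma$ in $\Sigma$ that starts at $w$ and has $z$-coordinate $z(w)+\gamma$. For fixed $\gamma$, the coefficients of $w*\gamma$ are regular functions of $w$.

For $w \in \Sigma(\bF)$, let $\Phi_w(z)=\Phi(w+(z,G(z)))$, with $G$ as in \S \ref{ss:chart}, so that $\Phi(w*\gamma)=\Phi_w(\gamma)$. Let $J_w(z)$ be the Jacobian matrix of $\Phi_w$. Put
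\begin{displaymath}
Y_m(\Sigma,w)=\{\gamma \in \cA_m \mid \Phi_w(\gamma) \equiv 0 \bmod t^{m+1}\}.
\end{displaymath}
If $\Phi(w)=0$ and $m \le d$, then this is a cone defined in degree $\le d$. Its codimension measures how far $\Phi|_{\Sigma}$ is from vanishing to order $m+1$ at $w$. The key result is the following.

\begin{proposition} \label{prop:key}
Suppose $\Phi$ has at least $Q^{n-s}$ zeros in $\bF^n$, where $s \ge 1$ is an integer. Then there is a chart $\Sigma$ of codimension at most $6s$ and a zero $w \in \Sigma(\bF)$ of $\Phi$ such that $Y_{d-1}(\Sigma,w)$ has codimension at most $s/M$.
\end{proposition}

\subsection{Charts of bounded level}

We will bound the codimension of a chart by showing that a chart of large codimension has few rational points. For this we need a measure of the complexity of its equations. Put $D_m=(\Lambda d)^{(m+1)^2}$.

\begin{definition}
A chart $\Sigma$ of codimension $r$ has \defn{level $m$} if there are regular functions $y_1,\ldots,y_N$ on $\Sigma$, polynomials $H_1,\ldots,H_N$ over $\bF$ in $z$ and $y$, and positive integers $\omega_i$ and $\delta_i$, with the following properties.
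\begin{enumerate}
\item Each $H_i(z,y)$ vanishes on $\Sigma$, and $\det(\partial H_i/\partial y_j)$ is nowhere zero on $\Sigma$.
\item We have $y_i=u_i$ and $\omega_i=1$ for $1 \le i \le r$.
\item If each $z_j$ has weight $1$ and $y_j$ has weight $\omega_j$, then $H_i$ has weighted degree at most $\delta_i$.
\item We have $N \le (\Lambda d)^m r$, each $\delta_i$ is at most $D_m$, and $\prod_i \delta_i/\omega_i \le D_m^r$.
\end{enumerate}
\end{definition}

For example, $\bA^n$ is a chart of level $0$, with $r=N=0$.

\begin{lemma} \label{lem:count}
A chart $\Sigma$ of codimension $r$ and level $m \le d-1$ satisfies $|\Sigma(\bF)| \le Q^{n-r/2}$.
\end{lemma}

\begin{proof}
By (a) and (b), the points of $\Sigma$ with a given value of $z$ give distinct isolated zeros of the system $H(z,-)$. By Lemma~\ref{lem:bezout}, there are at most $D_m^r \le Q^{r/2}$ of them.
\end{proof}

For $\gamma \in \cA_m(\bF)$, define a tuple $E_{\gamma}$ of regular functions on $\Sigma$ by
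\begin{displaymath}
E_{\gamma}(w)=[t^m]\,\Phi(w*\gamma).
\end{displaymath}
Its Taylor series at $w$ is $[t^m]\,\Phi_w(z+\gamma)$, and so its Jacobian matrix at $w$ is $[t^m]\,J_w(\gamma)$. Let $R(w,\gamma)$ be the row space of this matrix. We now show that imposing equations of this kind raises the level by one.

\begin{lemma} \label{lem:cut}
Let $\Sigma$ be a chart of codimension $r$ and level $m \le d-2$, and let $\gamma^1,\ldots,\gamma^L \in \cA_m(\bF)$ with $L \le \Lambda$. Let $\rho \ge 0$ be an integer, and let $U \subset \Sigma(\bF)$ be a non-empty set such that every $w \in U$ satisfies
\begin{displaymath}
E_{\gamma^1}(w)=\cdots=E_{\gamma^L}(w)=0, \qquad \dim \sum_{l=1}^L R(w,\gamma^l) \ge \rho.
\end{displaymath}
Then there is a chart $\Sigma' \subset \Sigma$ of codimension $r+\rho$ and level $m+1$ that contains at least half of $U$. Moreover, $\Sigma'$ is open in the zero scheme of $\rho$ linear combinations of the entries of the $E_{\gamma^l}$.
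\end{lemma}

\begin{proof}
Choose uniformly at random $\rho$ linear combinations $E_1,\ldots,E_{\rho}$ of the entries of the $E_{\gamma^l}$, and $\rho$ vectors $v_1,\ldots,v_{\rho} \in \bF^{n-r}$. For $w \in U$, the matrix $(\partial_{v_j}E_i(w))$ is invertible with probability at least $\prod_{i \ge 1}(1-Q^{-i})^2 \ge 1/2$. Fix a choice that works for at least half of $U$. After a linear change of the coordinates $z$, which does not affect the level, we may assume $\partial_{v_j}=\partial/\partial z_j$. Let $\Sigma'$ be the subscheme of $\Sigma$ where $E_1,\ldots,E_{\rho}$ vanish and this matrix is invertible. It becomes a chart of codimension $r+\rho$ when we move $z_1,\ldots,z_{\rho}$ to the $u$-coordinates.

It remains to bound the level. Let $y_i$, $H_i$, $\omega_i$, $\delta_i$ be the data for $\Sigma$. For $1 \le l \le L$ and $1 \le j \le m$, introduce the functions $y_{i,l,j}(w)=[t^j]\,y_i(w*\gamma^l)$ and the polynomials
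\begin{displaymath}
H_{i,l,j}=[t^j]\, H_i\bigg(z+\gamma^l,\; y+\sum_{k=1}^m y_{\bullet,l,k}\,t^k\bigg).
\end{displaymath}
These polynomials vanish on $\Sigma$. The Jacobian matrix of the $H_i$ and $H_{i,l,j}$ with respect to the $y_i$ and $y_{i,l,j}$ is block triangular, and each diagonal block is $(\partial H/\partial y)$. It is therefore invertible on $\Sigma$. Since the $u_i$ are among the $y_i$, each of $E_1,\ldots,E_{\rho}$ is given by a polynomial in $z$, the $y_i$, and the $y_{i,l,j}$.

For $\Sigma'$, we use the functions $y_i$, $y_{i,l,j}$, $z_1,\ldots,z_{\rho}$ and the polynomials $H_i$, $H_{i,l,j}$, $E_1,\ldots,E_{\rho}$. In the Jacobian matrix of this system, the Schur complement of the invertible block above is the matrix of derivatives of $E_1,\ldots,E_{\rho}$ along $\Sigma$ in the directions $z_1,\ldots,z_{\rho}$, by implicit differentiation. This matrix is invertible on $\Sigma'$. Thus (a) holds, and so does (b) after reordering.

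Put $\Delta=(\Lambda d)^{m+1}D_m$, and give $y_{i,l,j}$ weight $j\Delta$. Then $H_{i,l,j}$ has weighted degree at most $D_m+j\Delta$, and each $E_i$ has weighted degree at most $d+m\Delta$. These bounds are at most $d\Delta \le D_{m+1}$. There are at most $\Lambda mN \le (\Lambda d)^{m+1}r$ triples $(i,l,j)$, and so their total contribution to the product in (d) is at most
\begin{displaymath}
(1+D_m/\Delta)^{(\Lambda d)^{m+1}r} \le 3^r.
\end{displaymath}
The whole product is therefore at most $(3D_m)^rD_{m+1}^{\rho} \le D_{m+1}^{r+\rho}$. Finally, the number of functions is at most $(1+\Lambda m)N+\rho \le (\Lambda d)^{m+1}(r+\rho)$.
\end{proof}

\subsection{Proof of the key result}

Put $\kappa_m=sM^{m-d}$. We prove the following statement by induction on $m$, for $0 \le m \le d-1$:
\begin{itemize}
\item[$(\ast_m)$] There is a chart $\Sigma$ of level $m$ and a set $S \subset \Sigma(\bF)$ of zeros of $\Phi$ such that $|S| \ge Q^{n-s-2sm/d}$, and such that $\codim Y_m(\Sigma,w) \le \kappa_m$ for all $w \in S$.
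\end{itemize}
In $(\ast_m)$ we have $|S| \ge Q^{n-3s}$, and so $\Sigma$ has codimension at most $6s$ by Lemma~\ref{lem:count}. Thus $(\ast_{d-1})$ implies Proposition~\ref{prop:key}. The statement $(\ast_0)$ holds with $\Sigma=\bA^n$, since $\cA_0$ is a point.

Suppose that $\Sigma$ and $S$ satisfy $(\ast_m)$ for some $m \le d-2$. Put
\begin{displaymath}
a=d^3\kappa_m, \qquad L=\frac{s}{da}=\frac{M^{d-m}}{d^4}, \qquad b=\frac{80s}{L}=80da.
\end{displaymath}
Note that $L$ is a positive integer with $L+1 \le \Lambda$. For $w \in S$, let $\Gamma(w)$ be the set of $\bF$-points of $Y_m(\Sigma,w)$. By Proposition~\ref{prop:points}, we have
\begin{equation} \label{eq:gamma}
|\Gamma(w)| \ge Q^{-a}\,|\cA_m(\bF)|.
\end{equation}
If $\gamma \in \Gamma(w)$ then $E_{\gamma}(w)=0$. We use $z$ to identify the tangent spaces of $\Sigma$ with $\bA^{n-r}$.

\begin{lemma} \label{lem:key-1}
There is a chart $\Sigma' \subset \Sigma$ of level $m+1$ and a set $S' \subset S \cap \Sigma'(\bF)$ with $|S'| \ge Q^{-2s/d}|S|$ that has the following property. For each $w \in S'$, at least half of the arcs $\gamma \in \Gamma(w)$ are such that the restriction of $[t^m]\,J_w(\gamma)$ to $T_w\Sigma'$ has rank at most $b$.
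\end{lemma}

\begin{proof}
Choose $w \in S$ uniformly at random, and then choose $\gamma^0,\ldots,\gamma^L \in \Gamma(w)$ uniformly and independently. Put $R_l=R(w,\gamma^l)$ and $R=R_0+\cdots+R_L$.

We first show that $R$ is usually small. Fix a tuple $(\gamma^0,\ldots,\gamma^L)$ in $\cA_m(\bF)$. By Lemmas~\ref{lem:cut} and~\ref{lem:count}, there are at most $2Q^{n-5s}$ points $w \in S$ for which every $\gamma^l$ lies in $\Gamma(w)$ and $\dim R \ge 10s$. Summing over tuples, and using \eqref{eq:gamma} and $a(L+1) \le s$, we find
\begin{displaymath}
\Pr(\dim R \ge 10s) \le Q^{a(L+1)} \cdot \frac{2Q^{n-5s}}{|S|} \le 2Q^{-s} \le \frac18.
\end{displaymath}

Let $e_l$ be the codimension of $\sum_{k \ne l}R_k$ in $R$. This is at most the codimension of $\sum_{k<l}R_k$ in $\sum_{k \le l}R_k$, and so $e_0+\cdots+e_L \le \dim R$. The distribution is symmetric in the $\gamma^l$. Hence, by Markov's inequality, the probability that $\dim R<10s$ and $e_0>b$ is at most $10s/((L+1)b) \le 1/8$. Therefore the event
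\begin{displaymath}
\dim R<10s \quad \text{and} \quad e_0 \le b
\end{displaymath}
has probability at least $3/4$. Call an outcome $(w,\gamma^1,\ldots,\gamma^L)$ \defn{good} if, conditional on it, this event has probability at least $1/2$. A good outcome occurs with probability at least $1/2$.

By \eqref{eq:gamma} and averaging, there is a single tuple $(\gamma^1,\ldots,\gamma^L)$ that forms a good outcome with at least $\frac12 Q^{-aL}|S|$ points $w$. For these points, $R_1+\cdots+R_L$ has dimension less than $10s$. Let $\rho$ be the most common dimension, and let $U$ be the set of these points at which it occurs. Let $\Sigma'$ be the chart provided by Lemma~\ref{lem:cut}, and put $S'=U \cap \Sigma'(\bF)$. Since $aL=s/d$ and $Q \ge 40^d$, we have
\begin{displaymath}
|S'| \ge \frac{Q^{-s/d}|S|}{40s} \ge Q^{-2s/d}|S|.
\end{displaymath}
For $w \in S'$, the annihilator of $T_w\Sigma'$ is a subspace of $R_1+\cdots+R_L$ of dimension $\rho$, and so is all of it. Thus $e_0$ is exactly the rank of $[t^m]\,J_w(\gamma^0)$ on $T_w\Sigma'$. The stated property now follows from goodness.
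\end{proof}

\begin{lemma} \label{lem:key-2}
For $w \in S'$, we have $\codim Y_{m+1}(\Sigma',w) \le \kappa_{m+1}$.
\end{lemma}

\begin{proof}
Put $T=T_w\Sigma'$, and consider the cones
\begin{align*}
C_1 &= \{(\gamma,v) \in \cA_m \times T \mid [t^m]\,J_w(\gamma)\,v=0\}, \\
C_2 &= \{(\gamma,\eta) \in \cA_m \times \cA_m \mid J_w(\gamma)\,\eta \equiv 0 \bmod t^{m+1}\},
\end{align*}
where $\cA_m$ and $J_w$ refer to $\Sigma$. By \eqref{eq:gamma} and Lemma~\ref{lem:key-1}, the density of $C_1$ is at least $\frac12Q^{-a-b}$. Its equations have degree at most $d$. If its codimension is $c \ge 1$, then Lemma~\ref{lem:sz} bounds its density by $(d/Q)^c \le \frac12Q^{-c/2}$. Hence $\codim C_1 \le 2(a+b)$. The cone $C_2$ contains the tangent bundle of the smooth locus of the reduced variety $Y_m(\Sigma,w)$, and so $\codim C_2 \le 2\kappa_m$.

Let $\alpha \in \cA_{m+1}(\Sigma')$. The formal arc $w*\alpha$ in $\Sigma'$ is also an arc in $\Sigma$. Put $\gamma=z(w*\alpha)-z(w)$, where $z$ denotes the coordinates of $\Sigma$, so that $\Phi(w*\alpha)=\Phi_w(\gamma)$. The coefficients of $\gamma$ are polynomials in $\alpha$ that vanish at $\alpha=0$, and $\gamma_1 \in T$. Write $d\gamma/dt=\gamma_1+\eta$. We impose the conditions
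\begin{displaymath}
(\gamma,\eta) \in C_2, \qquad (\gamma,t\gamma_1) \in C_2, \qquad (\gamma,\gamma_1) \in C_1,
\end{displaymath}
in which all series are truncated modulo $t^{m+1}$. By Lemma~\ref{lem:cone}, these conditions define a subset of $\cA_{m+1}(\Sigma')$ of codimension at most
\begin{displaymath}
4\kappa_m+2(a+b)=(4+2d^3+160d^4)\,\kappa_m \le \kappa_{m+1}.
\end{displaymath}
The last two conditions together say that $J_w(\gamma)\gamma_1 \equiv 0 \bmod t^{m+1}$. Combining this with the first, we obtain
\begin{displaymath}
\frac{d}{dt}\Phi_w(\gamma)=J_w(\gamma)(\gamma_1+\eta) \equiv 0 \bmod t^{m+1}.
\end{displaymath}
Since $\Phi(w)=0$ and $m+1<p$, it follows that $\Phi_w(\gamma) \equiv 0 \bmod t^{m+2}$. Thus the above subset is contained in $Y_{m+1}(\Sigma',w)$.
\end{proof}

The two lemmas show that $\Sigma'$ and $S'$ satisfy $(\ast_{m+1})$. This completes the proof of Proposition~\ref{prop:key}.

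\subsection{Proof of the theorems}

We now subtract a form of small strength from $f$ and iterate. Iterations of this kind are used for multilinear forms in \cite{MZ2,CY2}.

\begin{proof}[Proof of Theorem~\ref{thm:large}]
We use induction on $c=\brk(f)$. If $c=0$ then $f=0$, so suppose $c \ge 1$. By Proposition~\ref{prop:points}, $\Sing(f)$ has density at least $Q^{-s}$, where $s=d^3c$. Let $\Sigma$ and $w$ be given by Proposition~\ref{prop:key} for $\Phi=\nabla f$, and put $f'=f_{\Sigma,w}$. By Lemma~\ref{lem:taylor}(b),
\begin{displaymath}
\str(f-f') \le 6d^4c.
\end{displaymath}

Recall that $f'$ is the degree $d$ part of $\phi(z)=f(w+(z,G(z)))$. Suppose that $v$ is a vector for which the arc $tv$ lies in $Y_{d-1}(\Sigma,w)$. By the chain rule, $\nabla\phi(tv) \equiv 0 \bmod t^d$. The coefficient of $t^{d-1}$ gives $\nabla f'(v)=0$, and Euler's formula gives $f'(v)=0$. By Lemma~\ref{lem:cone}, the set of such $v$ has codimension at most $s/M$. Hence $\brk(f') \le s/M \le c/2$. By induction, $\str(f') \le 6d^4c$, and the result follows.
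\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
We have $\log Q_0=O(d^3\log d)$ and $q>d$. Thus $q^k \ge Q_0$ for some $k=O(d^3)$. Apply Theorem~\ref{thm:large} over $\bF_{q^k}$, and then Lemma~\ref{lem:descent}.
\end{proof}

\section{Arbitrary characteristic} \label{s:small}

When $p \le d$, a power series cannot be recovered from its derivative, and the proof of Lemma~\ref{lem:key-2} breaks down. In this section, we instead find an exact smooth point over a larger extension field. We use the standard properties of perverse sheaves \cite{BBD}. By a \defn{constituent} of a complex of sheaves, we mean a simple subquotient of one of its perverse cohomology sheaves.

\subsection{A geometrically irreducible subvariety}

We need the following bound of Wan and Zhang \cite[\S 1.3]{WZ}. If $V \subset \bA^r$ is cut out by any number of polynomials of degree $\le d$ over $\overline{\bF}_q$, and $h$ is a polynomial of degree $\le d$, then
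\begin{equation} \label{eq:wz}
\sum_i \dim H^i_c(V,h^*\cL_{\psi}) \le 3^{r+1}\binom{2r+1}{r+1}(2d+1)^r.
\end{equation}
Here $\cL_{\psi}$ is the Artin--Schreier sheaf. For $r \ge 1$ and $d \ge 2$, the right side is at most $(90d)^r$.

\begin{proposition} \label{prop:irred}
Let $d \ge 2$, and let $X \subset \bA^n$ be a cone of codimension $c \ge 1$ cut out by forms of degree $\le d$ over $\bF_q$. Then $X$ contains a geometrically irreducible closed subvariety $Z$, defined over $\bF_q$, of codimension $r \le d^3c$ in $\bA^n$ and of degree at most $(90d)^r$.
\end{proposition}

\begin{proof}
Regard the constant sheaf $\Ql$ on $X$ as a sheaf on $\bA^n$ over $\bF_q$. For every $k$, the indicator function of $X(\bF_{q^k})$ is an integer linear combination of the trace functions of its finitely many constituents.

Each constituent $\cP$ is the intermediate extension of a shifted lisse sheaf on a smooth connected locally closed subvariety $U$. Suppose the support of $\cP$ is not geometrically irreducible. Then $U$ is a scheme over $\bF_{q^e}$ for some $e>1$, and so $U \to \bA^n$ factors through the finite \'etale map $\bA^n \otimes \bF_{q^e} \to \bA^n$. Thus $\cP$ is a push-forward along this map, and its trace function vanishes on $\bF_{q^k}^n$ unless $e$ divides $k$.

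It follows that, for all large primes $k$, the set $X(\bF_{q^k})$ is covered by those supports of constituents that are geometrically irreducible. By Proposition~\ref{prop:points}, this set has at least $q^{k(n-d^3c)}$ elements. Letting $k \to \infty$, we find a constituent $\cP$ whose support $Z$ is geometrically irreducible and has codimension $r \le d^3c$.

To bound the degree, we work over $\overline{\bF}_q$. Let $L \cong \bA^r$ be a general fiber of a general linear map $\bA^n \to \bA^{n-r}$. By generic base change, each of our constituents restricts to a perverse sheaf on $L$, after a shift by $r-n$. The restriction of $\cP$ is a sum of non-zero skyscraper sheaves, one at each of the $\deg(Z)$ points of $Z \cap L$. Hence the constant sheaf on $X \cap L$ has at least $\deg(Z)$ constituents that are skyscrapers.

We now apply the Fourier transform on $L$, which preserves perversity \cite[\S 1.3]{Laumon}. The generic stalk of a perverse sheaf on $\bA^r$ is concentrated in one degree. The total dimension of the generic stalk of a complex is therefore the sum of the generic ranks of its constituents, counted with multiplicity. The Fourier transform of a simple skyscraper has generic rank one. Thus, for a general linear form $h$ on $L$, we have
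\begin{displaymath}
\deg(Z) \le \sum_i \dim H^i_c(X \cap L,h^*\cL_{\psi}).
\end{displaymath}
The result follows from \eqref{eq:wz}.
\end{proof}

\subsection{Smooth points}

We require a form of the Lang--Weil estimate that does not involve the dimension. Cafure and Matera \cite[Theorem~5.2]{CaM} show that a geometrically irreducible hypersurface $H \subset \bA^{e+1}$ over $\bF_Q$ of degree at most $\Delta$ satisfies
\begin{equation} \label{eq:cm}
|H(\bF_Q)| \ge Q^e-\Delta^2Q^{e-1/2}-5\Delta^{13/3}Q^{e-1}.
\end{equation}

\begin{lemma} \label{lem:smooth}
Let $Z \subset \bA^n$ be a geometrically irreducible variety over $\bF_Q$ of codimension $r \ge 1$ and degree at most $\Delta$. If $Q \ge 20(r+1)\Delta^5$ then $Z$ has a smooth $\bF_Q$-point.
\end{lemma}

\begin{proof}
We may assume $e=\dim Z>0$. Reorder the coordinates so that $x_1,\ldots,x_e$ form a separating transcendence basis of the function field of $Z$. This field has degree at most $\Delta$ over $\bF_Q(x_1,\ldots,x_e)$. Since $Q>\binom{\Delta}{2}$, some $\bF_Q$-linear combination $y$ of the other coordinates is a primitive element. Thus $(x_1,\ldots,x_e,y)$ maps $Z$ birationally to a geometrically irreducible hypersurface $H=\{h=0\}$ of degree at most $\Delta$, and $\partial h/\partial y$ does not vanish identically on $H$.

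Each of the $r$ coordinates $x_j$ with $j>e$ satisfies an equation over $\bF_Q[x_1,\ldots,x_e]$ on $Z$ of total degree at most $\Delta$. Let $g$ be the product of $\partial h/\partial y$ and the leading coefficients of these equations. Over the locus $g \ne 0$, the map $Z \to H$ is finite and birational with smooth target, and hence is an isomorphism. At most $(r+1)\Delta^2Q^{e-1}$ rational points of $H$ satisfy $g=0$. By \eqref{eq:cm} and the hypothesis on $Q$, there is a rational point of $H$ with $g \ne 0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
We may assume $c=\brk(f) \ge 1$. Let $Z \subset \Sing(f)$ be as in Proposition~\ref{prop:irred}, of codimension $r \le d^3c$. By Lemma~\ref{lem:smooth}, $Z$ has a smooth point $w$ over $\bF_{q^k}$ for some $k=O(r(1+\log_q d))$. The form $f$ vanishes on $Z$, and $\nabla f(w)=0$. By Lemma~\ref{lem:taylor}(b), $f$ has strength at most $(d-1)r$ over $\bF_{q^k}$. Lemma~\ref{lem:descent} now gives
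\begin{displaymath}
\str(f) \le k(d-1)r=O\big(d^7(1+\log_q d)\,c^2\big). \qedhere
\end{displaymath}
\end{proof}

\section{Application to bias} \label{s:bias}

In this section, we prove Theorem~\ref{thm:bias}. By Theorem~\ref{thm:main}, it is enough to bound the Birch rank of a biased polynomial without losing an exponential factor. Kazhdan and Schlank \cite{KS} related bias to the singular locus using \'etale cohomology. We follow their approach, and make the estimate independent of $n$ by bounding each Betti number separately, with the Lefschetz argument used in \cite{WZ}.

\begin{proposition} \label{prop:bias}
Suppose $d \ge 2$ and $q \ge (d+1)^3$. Let $P$ be a polynomial of degree $d$ over $\bF_q$ with leading form $f$, and put $c=\brk(f)$. Then $\bias(P) \le q^{(8-c)/6}$.
\end{proposition}

We write $b_i(Y)=\dim H^i(Y,\Ql)$, where cohomology is taken over $\overline{\bF}_q$.

\begin{lemma} \label{lem:betti}
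If $Y \subset \bP^{m+1}$ is a hypersurface of degree $d$, then $b_{2m-j}(Y) \le 2(d+1)^{j+1}$ for all $j \ge 0$.
\end{lemma}

\begin{proof}
By \cite[\S 1.2]{WZ}, the compactly supported Betti numbers of a hypersurface of degree $\le d$ in $\bA^k$ sum to at most $(d+1)^k$. Stratifying $\bP^{m+1}$ by affine spaces, we see that the Betti numbers of $Y$ sum to at most $2(d+1)^{m+1}$. This proves the lemma when $j \ge m$.

Suppose $j<m$, put $i=2m-j$, and let $Y'$ be a general hyperplane section of $Y$. Since $i>m$, the Gysin map $H^{i-2}(Y')(-1) \to H^i(Y)$ is surjective. This is Deligne's form of the weak Lefschetz theorem (see \cite[\S 3.4]{Katz} and \cite{WZ}). Indeed, generic base change identifies the source with $H^i_{Y'}(Y)$, and $H^i(Y \setminus Y')$ vanishes because $Y \setminus Y'$ is affine of dimension $m$. Thus $b_{2m-j}(Y) \le b_{2(m-1)-j}(Y')$, and we conclude by induction on $m$.
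\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:bias}]
We may assume $c>8$. Put $m=n-1$. For $a \in \bF_q$, let $Y_a \subset \bP^n$ be the hypersurface defined by the homogenization of $P-a$. Its part at infinity does not depend on $a$. Since $\sum_a \psi(a)=0$, we have
\begin{equation} \label{eq:sum}
\sum_{x \in \bF_q^n}\psi(P(x))=\sum_{a \in \bF_q}\psi(a)\,\big(|Y_a(\bF_q)|-|\bP^m(\bF_q)|\big).
\end{equation}

A singular point of $Y_a$ at infinity lies in the projectivization of $\Sing(f)$. Hence the singular locus of $Y_a$ has dimension at most $n-c$. Now, if a projective complete intersection of dimension $m$ has singular locus of dimension at most $e$, where $0 \le e \le m-2$, then its cohomology agrees with that of $\bP^m$, as a Galois module, in all degrees $\ge m+e+2$; see \cite[\S 3]{GL}. For $Y_a$, these are the degrees $2m-j$ with $j \le c-3$. By Deligne's theorem \cite{Deligne}, the eigenvalues of Frobenius in degree $2m-j$ have absolute value at most $q^{m-j/2}$. The trace formula and Lemma~\ref{lem:betti} thus give
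\begin{displaymath}
\big|\,|Y_a(\bF_q)|-|\bP^m(\bF_q)|\,\big| \le \sum_{j \ge c-2} 3(d+1)^{j+1}q^{m-j/2}.
\end{displaymath}
We have $(d+1)q^{-1/2} \le q^{-1/6} \le 2/3$. It follows from \eqref{eq:sum} that
\begin{displaymath}
\bias(P) \le 9(d+1)\,q^{-(c-2)/6} \le q^{(8-c)/6}. \qedhere
\end{displaymath}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bias}]
By Proposition~\ref{prop:bias}, we have $\brk(f) \le 6s+8 \le 14s$. Since $\log_q d \le 1$, both statements follow from Theorem~\ref{thm:main}.
\end{proof}

\begin{thebibliography}{BBD}
\bibitem[CY1]{CY1} Qiyuan Chen, Ke Ye. Geometry of multilinear varieties over infinite fields and its applications. \arxiv{2605.04859}
\end{thebibliography}

\end{document}
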